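\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\opt}{\mathsf{opt}}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\last}{\mathsf{last}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calX}{\mathcal{X}}

\begin{document}

\title{Strongly Connecting Terminals in Weighted Planar Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Directed network design asks for a cheap subgraph of a digraph that contains paths between prescribed terminals.
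In undirected planar graphs, the basic problems of this kind have constant-factor approximations, even with node weights.
For their directed versions, planarity has so far led to logarithmic and polylogarithmic ratios, by way of shortest-path separators.

In the \emph{Strongly Connected Steiner Subgraph} (SCSS) problem, we are given $k$ terminals and seek a minimum-weight subgraph in which each terminal can reach every other.
The best published polynomial-time ratio for planar digraphs is $O(\log k)$, which follows from work of Friggstad and Mousavi (ICALP 2023).

We give a deterministic polynomial-time constant-factor approximation for SCSS on planar digraphs with node and arc weights.
Its main ingredient is a constant-factor approximation for Directed Steiner Tree on planar instances whose terminals induce a weakly connected subgraph.
\end{abstract}

\section{Introduction}
Steiner problems become much harder when edges have directions.
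Two directed problems generalize the undirected Steiner tree problem.
In {\sc Directed Steiner Tree} (DST), a root has to reach each of $k$ terminals.
In {\sc Strongly Connected Steiner Subgraph} (SCSS), the $k$ terminals have to reach each other.
Both admit polynomial-time $O(k^\varepsilon)$-approximations for every fixed $\varepsilon>0$~\cite{Charikar}, and neither admits an $O(\log^{2-\varepsilon}k)$-approximation unless $\mathsf{NP}$ has randomized quasi-polynomial time algorithms~\cite{HK}.
On $n$-node digraphs, SCSS can be solved exactly in time $n^{O(k)}$~\cite{FR}, and approximated within a factor of 2 in time $3^k n^{O(1)}$~\cite{CHK}.

Planarity helps considerably in the undirected case.
Edge-weighted {\sc Steiner Tree} has a PTAS in planar graphs~\cite{BKM}.
For node weights, Demaine et al.~\cite{DHK} gave a primal-dual 6-approximation, and Berman and Yaroslavtsev~\cite{BY} later reached the ratio $2.4$.
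These two analyses count incidences between dual variables and solution nodes in a planar bipartite graph, as Goemans and Williamson~\cite{GW} had done for feedback problems.

Less is known for planar \emph{digraphs}.
Chitnis et al.~\cite{CFHM} solve planar SCSS exactly in time $f(k)\,n^{O(\sqrt k)}$.
Friggstad and Mousavi~\cite{FMlog} obtained an $O(\log k)$-approximation for planar DST, also with node weights, by recursively buying Thorup's shortest-path separators~\cite{Thorup}.
Running it on a digraph and on its reverse gives an $O(\log k)$-approximation for planar SCSS; to our knowledge, this is the best published polynomial-time ratio.
Chekuri et al.~\cite{CJKZZ} bounded the integrality gap of the cut relaxation of planar DST by $O(\log^2k)$.
Chekuri and Jain~\cite{CJ} gave a polylogarithmic approximation for planar {\sc Directed Steiner Forest}, which contains both problems, and pointed out that no known lower bound excludes a constant ratio.
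A constant ratio is known for planar DST when no two non-terminals are adjacent~\cite{FMqb}.

The logarithm in the separator method is the depth of the recursion, each level of which may cost as much as an optimal solution.
We ask whether planar SCSS can be approximated in polynomial time within a factor that does not depend on $k$.

\subsection{Our results}
An instance of node-weighted SCSS consists of a digraph $G=(V,E)$, weights $w\colon V\to\mathbb{Q}_{\ge0}$ and terminals $T\subseteq V$.
A set $S\supseteq T$ is \emph{feasible} if $T$ lies in one strong component of $G[S]$, and $\opt$ denotes the least weight of a feasible set.
Arc weights can be modelled by subdividing arcs.

\begin{theorem}\label{thm:main}
SCSS on node-weighted planar digraphs has a deterministic polynomial-time $O(1)$-approximation.
\end{theorem}

Our proof gives the ratio $6628$, which we have not tried to optimize.
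Most of the work goes into the following result on DST.

\begin{theorem}\label{thm:dst}
Let $G$ be a planar digraph with arc costs $c\ge 0$, let $Z$ be a node set such that $G[Z]$ is weakly connected, and let $r\in Z$ be a node that can reach all of $Z$.
In deterministic polynomial time, one can find an arc set that contains a path from $r$ to every node of $Z$ and costs at most $3308$ times as much as the cheapest such set.
\end{theorem}

Since arcs may be prohibitively expensive, the hypothesis only says that the terminals can be joined up by curves through the faces of $G$.
This is the case, for example, in the planar instances of~\cite{FMqb}.
We do not obtain a constant ratio for unrestricted planar DST.
The usual reduction from DST to SCSS adds arcs from the terminals back to the root, and so does not preserve planarity.

\subsection{Our approach}
Growing dual moats \emph{backwards} from the terminals, as one would for DST, produces moats that overlap.
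In SCSS, however, every terminal must also be left, so we may grow moats \emph{forwards} and merge them as soon as they touch.
The resulting primal-dual algorithm does not connect the terminals in any directed sense.
It does return a cheap, weakly connected set $Z\supseteq T$, every node of which is reachable from a terminal.
Once $Z$ is bought, an optimal solution reaches all of it for free, and we may treat all of its nodes as terminals.
This reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:dst}.

To prove Theorem~\ref{thm:dst}, we cut the plane open along a spanning tree of $G[Z]$, an operation familiar from planar approximation schemes~\cite{BKM}.
All terminals then lie on the boundary of a disk.
We strengthen the flow relaxation by variables for full components, as in~\cite{BGRS}, and by inequalities for intervals of the boundary.
This LP can be solved with a variant of the dynamic program of Erickson et al.~\cite{EMV}.

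We round it in two stages.
The first stage buys a path into each interval that the fractional components enter with constant total weight.
Independent sampling would lose a logarithmic factor here.
Instead, we sample at a sequence of increasing rates, and apply the higher rates only to those arcs at which the lower rates have failed.
This is in the spirit of quasi-uniform sampling for geometric set cover~\cite{Var,CGKS}.
The second stage just computes a minimum arborescence with respect to shortest-path distances.
Such an arborescence is expensive if many of its paths ought to share arcs.
We show by a planar incidence count that, after the first stage, the fractional solution no longer relies on such sharing.

\section{Approximation algorithm for SCSS on planar digraphs}
Paths in digraphs are directed, whereas \emph{connected} and \emph{component} always refer to the underlying undirected graph.
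We use two standard facts.
\begin{enumerate}
\item[(F1)] A simple bipartite planar graph on $N\ge3$ nodes has at most $2N-4$ edges.
\item[(F2)] Let $H$ be a connected plane graph, $W$ a nonempty connected node set, and $Y$ a component of $H-W$.
Then $H-Y$ is connected.
Hence, by planar duality, some simple closed curve separates $Y$ from the other nodes, crosses each edge between $Y$ and $W$ once, and is otherwise disjoint from $H$.
\end{enumerate}

\subsection{Skeletons}
Consider a feasible planar SCSS instance with $|T|\ge2$.
As every solution contains $T$, we may assume that terminals have weight zero.

\begin{definition}
A \emph{skeleton} is a set $Z\supseteq T$ such that $G[Z]$ is connected and every node of $Z$ is reachable in $G[Z]$ from a node of $T$.
\end{definition}

The counting in the next proof follows~\cite{GW,DHK}.

\begin{lemma}\label{lem:skeleton}
A skeleton of weight at most $6\,\opt$ can be found in polynomial time.
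\end{lemma}
\begin{proof}
We grow a set $A$, initially $T$ in any order, and call the components of $G[A]$ \emph{moats}.
A moat $C$ \emph{exposes} a node $v\notin C$ if some arc goes from $C$ to $v$; such a node lies outside $A$.
While there are at least two moats, raise a variable $y_C$ at unit rate for every moat $C$.
The \emph{load} of $v$ is the sum of $y_C$ over all past and present moats that expose $v$.
When the load of an exposed node $v$ equals $w(v)$, add $v$ to $A$, one node at a time.
The \emph{parent} of $v$ is the in-neighbour of $v$ that joined $A$ first.
Following parents from any node of $A$ leads to a terminal in the same moat.

While there are two moats, every feasible set contains a path leaving any given moat $C$, and hence a node exposed by $C$.
So the process ends with a single moat, and $\sum_C y_C\le\opt$ because no load exceeds the corresponding weight.

If adding $v$ merges $j\ge2$ moats, \emph{mark} $v$, and mark one neighbour of $v$ in each of the $j-1$ merged moats that do not contain its parent.
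Let $Z$ consist of $T$, the marked nodes and their ancestors.
By induction over the merges, the terminals, the nodes marked so far and their ancestors induce a connected subgraph in each moat.
Thus $Z$ is a skeleton.

The weight of $Z$ equals its final load.
Consider a moment with $\mu\ge2$ moats.
A merge of $j$ moats marks at most $j\le2(j-1)$ nodes, so fewer than $2\mu$ nodes are marked after this moment.
Every currently exposed node of $Z$ lies on the parent chain of one of them.
The parent of a currently exposed node is already in $A$, as are all further ancestors, so each chain contains at most one such node.
Now contract the moats and apply (F1) to the moats and the exposed nodes of $Z$.
There are at most $6\mu$ pairs $(C,v)$ such that $C$ exposes $v\in Z$.
So the load of $Z$ grows at most six times as fast as $\sum_Cy_C$.
\end{proof}

\subsection{Interval inequalities}
From now on, let $(G,c,Z,r)$ be as in Theorem~\ref{thm:dst}, with $|Z|\ge2$, and call the nodes of $Z$ terminals.
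We delete loops and all nodes that $r$ cannot reach, and embed $G$ in the sphere.

Take a spanning tree of $G[Z]$ and draw a new undirected edge alongside each of its arcs.
Let $M$ be the tree formed by the new edges.
Cutting the sphere along $M$ gives a closed disk.
Its boundary consists of $m=2|Z|-2$ copies of terminals, called \emph{corners}, and $m$ sides of edges of $M$, called \emph{gaps}.
The digraph $G$ turns into a digraph $G^\circ$ in the disk, with the same arcs and the same non-terminals.

An \emph{interval} is a nonempty proper subset of the corners that is consecutive along the boundary.
A \emph{chord} for an interval $I$ is a simple curve in the disk that joins the two gaps bounding $I$, avoids all nodes, and meets each arc at most once, in a crossing.
The side of the chord that contains $I$ is its \emph{inner side}.

\begin{definition}
A \emph{full tree} is an out-tree in $G^\circ$ with at least one arc, whose root and leaves are corners, and whose other nodes are not.
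It \emph{enters} an interval $I$ if its root is outside $I$ and one of its leaves is in $I$.
\end{definition}

We use a variable $z_K$ for each full tree $K$, and write $z(I)$ for the sum of $z_K$ over the trees entering $I$.
For a flow $f$, let $\ex_f(I)$ be the flow on the arcs of $G^\circ$ with head in $I$, minus the flow on those with tail in $I$.
Our relaxation is
\begin{equation}\label{lp}\tag{P}
\begin{aligned}
\min\quad & c^Tx\\
\text{s.t.}\quad & f^t\text{ is a unit $r$-$t$ flow in $G$ with }0\le f^t\le x &&\forall\, t\in Z\setminus\{r\},\\
& \ex_{f^t}(I)\le z(I) &&\forall\, t\in Z\setminus\{r\},\ \forall\text{ intervals }I,\\
& \textstyle\sum_{K\ni a}z_K\le x_a &&\forall\, a\in E,\\
& z\ge0.
\end{aligned}
\end{equation}
Note that $\sum_Kz_Kc(K)\le c^Tx$ for every feasible solution.

\begin{lemma}\label{lem:lp}
The optimum of \eqref{lp} is at most the optimum of the DST instance.
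An optimal solution of \eqref{lp} with polynomial support can be found in polynomial time.
\end{lemma}
\begin{proof}
An inclusion-minimal optimal DST solution is an arborescence whose leaves are terminals.
Let $x$ be its incidence vector and $f^t$ that of its $r$-$t$ path.
Splitting the arborescence at the terminals partitions it into full trees, and we set $z_K=1$ for these.
The $r$-$t$ path splits into root-leaf paths of distinct full trees.
The value $\ex_{f^t}(I)$ is at most the number of these paths that start outside $I$ and end in $I$, which is at most $z(I)$.

The dual of \eqref{lp} has polynomially many variables.
By the ellipsoid method~\cite{GLS}, it suffices to separate the dual constraints of the variables $z_K$.
That is, given prizes $\beta_I\ge0$ and arc lengths $\gamma_a\ge0$, we must find a full tree $K$ maximizing $\sum_{I:\,K\text{ enters }I}\beta_I-\gamma(K)$.

Fix the root, and number the corners $0,\dots,m-1$ along the boundary so that the root is $0$.
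Delete the arcs entering corner $0$ and the arcs leaving other corners, and let $d$ denote $\gamma$-distances in what remains.
For $h<j$, let $b(h,j)$ be the total prize of the intervals $[p,q]$ with $h<p\le j\le q$.
By charging each interval to its first leaf, we see that a tree with leaves $l_1<\dots<l_s$ collects the prize $b(0,l_1)+b(l_1,l_2)+\dots+b(l_{s-1},l_s)$.
For nodes $v$ and corners $1\le i\le j$, put $\Phi(v,i,i)=-d(v,i)$ and, if $i<j$,
\[
\Phi(v,i,j)=\max_{u,\ i\le h<h'\le j}\ \bigl(-d(v,u)+\Phi(u,i,h)+b(h,h')+\Phi(u,h',j)\bigr).
\]
By planarity, the leaves below any arc of a full tree are consecutive among its leaves.
So $\max_{i\le j}\,(b(0,i)+\Phi(0,i,j))$ is at least the value of every full tree rooted at $0$.
Conversely, a finite maximum is attained by a collection of paths whose union contains a full tree with the chosen leaves and no greater length.
\end{proof}

\subsection{Heavy intervals and bridges}
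Fix an optimal solution $(x,f,z)$ of \eqref{lp} with polynomial support.

\begin{definition}
An interval $I$ is \emph{heavy} if $z(I)>1/12$.
An arc set \emph{serves} $I$ if it contains a path of $G^\circ$ from a corner outside $I$ to a corner in $I$.
\end{definition}

The first rounding stage is the following theorem, which we prove in Section~\ref{sec:heavy}.

\begin{theorem}\label{thm:heavy}
In polynomial time, one can find an arc set $B$ with $c(B)\le3296\,c^Tx$ that serves every heavy interval.
\end{theorem}

We keep only one serving path for each heavy interval, and let $B$ be the union of these paths.
Let $Z^+\subseteq V$ consist of $Z$ and all ends of arcs of $B$.
Then every node of $Z^+$ is reachable from a terminal along arcs of $B$.

\begin{definition}
A \emph{bridge} is either a single arc with both ends in $Z^+$, or a component of $G-Z^+$ together with all arcs incident to it.
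In the second case, the component is the \emph{interior} of the bridge; in the first case, the interior is empty.
The nodes of a bridge in $Z^+$ are its \emph{attachments}.
A bridge \emph{touches} a node set if that set contains one of its attachments.
\end{definition}

The bridges partition the arcs of $G$.
For a bridge $X$ and a set $U\subseteq Z^+$, let $g_X(U)$ be the minimum, over all subsets $Y$ of the interior of $X$, of the $x$-value of the arcs of $X$ that enter $U\cup Y$.
This number depends only on which attachments of $X$ lie in $U$, and it is zero if $X$ does not touch $U$.

\subsection{The algorithm in detail}
Let $\dist$ denote distances in $G$ after the cost of every arc of $B$ has been set to zero.
Let $D$ be the digraph on $Z^+$ that has an arc $uv$ of cost $\dist(u,v)$ whenever this is finite.
The second rounding stage computes a minimum-cost spanning arborescence of $D$; see Algorithm~\ref{alg}.
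Its output is feasible since $Z\subseteq Z^+$.

\begin{algorithm}[ht]
\caption{ConnectedDST$(G,c,Z,r)$\label{alg}}
Cut the sphere open along $M$, and solve \eqref{lp}.\\
$B\leftarrow$ a union of paths serving all heavy intervals (Theorem~\ref{thm:heavy}).\\
$F\leftarrow$ a minimum-cost spanning arborescence of $D$ rooted at $r$.\\
\Return{$B$ together with a shortest $u$-$v$ path for each arc $uv\in F$.}
\end{algorithm}

For an SCSS instance $(G,w,T)$, fix $r\in T$ and compute a skeleton $Z$ by Lemma~\ref{lem:skeleton}.
Give each arc $uv$ the cost $w(v)$ if $v\notin Z$, and cost zero otherwise.
Run Algorithm~\ref{alg}, and let $S_{\rm out}$ consist of $Z$ and the heads of the returned arcs.
Repeat all of this, with the same $r$, in the reverse of $G$ to obtain $S_{\rm in}$.
Return $S_{\rm out}\cup S_{\rm in}$.

\subsection{Analysis of approximation ratio}
We bound the cost of $F$ through its dual.
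Recall that a family of sets is \emph{laminar} if any two members are disjoint or nested.

\begin{proposition}[Edmonds~\cite{Edmonds}, Fulkerson~\cite{Fulkerson}]\label{prop:dual}
There are a laminar family $\calL^*$ of nonempty subsets of $Z^+\setminus\{r\}$ and numbers $y_U>0$ for $U\in\calL^*$ such that $F$ costs $\sum_Uy_U$, and
\[
\sum_{U\in\calL^*:\ u\notin U,\ v\in U}y_U\le\dist(u,v)\qquad\text{for all }u,v\in Z^+.
\]
\end{proposition}

Call a nonempty subset of $Z^+\setminus\{r\}$ \emph{deficient} if no arc of $B$ enters it.
All members of $\calL^*$ are deficient, and every deficient set contains a terminal.
A single bridge can pay for a chain of these sets.

\begin{lemma}\label{lem:chain}
For every bridge $X$ and every chain $\calC\subseteq\calL^*$, we have $\sum_{U\in\calC}y_Ug_X(U)\le\sum_{a\in X}c_ax_a$.
\end{lemma}
\begin{proof}
For $u\in Z^+$, let $\pi(u)$ be the sum of $y_U$ over the sets $U\in\calC$ that contain $u$.
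By Proposition~\ref{prop:dual}, the formula $\pi(v)=\min_{u\in Z^+}(\pi(u)+\dist(u,v))$ extends $\pi$ to all of $V$.
It satisfies $\pi(v)-\pi(u)\le c_a$ for every arc $a=uv$, so $a$ enters $V_\theta=\{v:\pi(v)\ge\theta\}$ for a set of thresholds $\theta$ of measure at most $c_a$.
For each $U\in\calC$, we have $V_\theta\cap Z^+=U$ for a set of thresholds of measure $y_U$.
For those thresholds, the arcs of $X$ entering $V_\theta$ have $x$-value at least $g_X(U)$.
Integrating over $\theta$ proves the lemma.
\end{proof}

A bridge cannot pay for many disjoint sets in this way, since it may supply them all through the same arcs.
Call a bridge \emph{branching} for a family $\calL$ if it touches three pairwise disjoint members of $\calL$.
The next theorem, proved in Section~\ref{sec:laminar}, says that some member can do without the branching bridges.

\begin{theorem}\label{thm:laminar}
Every nonempty laminar family $\calL$ of deficient sets has a member $U$ with $\sum_Xg_X(U)\ge1/6$, where the sum is over the bridges that are not branching for $\calL$.
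\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dst}]
Start with $\calL=\calL^*$, and repeatedly remove the member given by Theorem~\ref{thm:laminar} until $\calL$ is empty.
For a bridge $X$, let $\calL_X$ consist of the sets that $X$ touches and that are removed while $X$ is not branching.
All of them are still in $\calL$ when the first of them is about to be removed, so no three of them are pairwise disjoint.
Hence $\calL_X$ has at most two minimal members, and is a union of two chains.
By Lemma~\ref{lem:chain},
\[
\frac16\sum_{U\in\calL^*}y_U\ \le\ \sum_X\sum_{U\in\calL_X}y_Ug_X(U)\ \le\ 2\,c^Tx .
\]
So $F$ costs at most $12\,c^Tx$, and the output of Algorithm~\ref{alg} costs at most $(3296+12)\,c^Tx$.
Lemma~\ref{lem:lp} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every terminal is reachable from $r$ in $G[S_{\rm out}]$ and reaches $r$ in $G[S_{\rm in}]$, so the output is feasible.
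Let $S^*$ be an optimal solution.
Since $Z$ is a skeleton, $r$ reaches all of $Z$ in $G[S^*\cup Z]$.
An arborescence witnessing this enters each node at most once, so it costs at most $\opt$.
Therefore $w(S_{\rm out})\le(6+3308)\,\opt$, and the same holds for $S_{\rm in}$.
\end{proof}

It remains to prove Theorems~\ref{thm:heavy} and~\ref{thm:laminar}.

\subsection{Serving the heavy intervals}\label{sec:heavy}
Send one point of a gap to infinity, so that $G^\circ$ is drawn in the upper half-plane with its corners at the points $1,\dots,m$ of the horizontal axis.
Every interval is then a range $[p,q]$ of corners, or the complement of a range $[p,q]$ with $1<p\le q<m$.

A leaf of a full tree is a \emph{right leaf} if it lies to the right of the root.
Call an interval $I$ \emph{right-heavy} if the trees with root outside $I$ and a right leaf in $I$ have total $z$-value more than $1/24$.
Every heavy interval is right-heavy in this drawing or in its mirror image.
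So it suffices to serve the right-heavy intervals at cost $1648\,c^Tx$.

We start with the complements of ranges.
They give an instance of priority line cover, a problem studied by Chakrabarty et al.~\cite{CGK}; we include the short primal-dual argument.

\begin{lemma}\label{lem:complement}
The right-heavy complements of ranges can be served at cost $48\,c^Tx$ in polynomial time.
\end{lemma}
\begin{proof}
Let $\rt(K)$ be the root of $K$ and $\last(K)$ its rightmost leaf.
Call $(p,q)$ a \emph{demand} if the complement of $[p,q]$ is right-heavy, and say that $K$ \emph{covers} it if $p\le\rt(K)\le q<\last(K)$.
Such a tree serves the complement of $[p,q]$, and $24z$ is a fractional cover of the demands.
We only use trees in the support of $z$.

While some demand is uncovered, choose one with largest $p$.
Raise its dual variable until, for some tree $K$ covering it, the dual variables of the demands covered by $K$ sum to $c(K)$, and select $K$.
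Finally, go through the selected trees in reverse order and discard those that are not needed.

Suppose that three remaining trees cover a chosen demand $(p,q)$.
Among them, let $K_1$ have the leftmost root, let $K_2$ have the rightmost leaf, and let $K$ differ from both.
The tree $K$ was selected no earlier than the iteration of $(p,q)$ and was not discarded.
So it is the only remaining tree that covers some demand $(p',q')$ that was uncovered at the start of that iteration.
Then $p'\le p$.
But now $K_1$ covers $(p',q')$ if $q'\le q$, and $K_2$ covers it if $q'>q$, a contradiction.
Hence the remaining trees cost at most twice the dual value, which is at most $24\sum_Kz_Kc(K)$ by weak duality.
\end{proof}

For ranges, we buy only parts of trees.

\begin{lemma}\label{lem:sampling}
Let $K_1,\dots,K_N$ be full trees, not necessarily distinct, and let $\nu\ge16$ be a power of two.
In time polynomial in $N$, $\nu$ and the size of the instance, one can find an arc set $B$ with
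\[
c(B)\le\frac{32}{\nu}\sum_{j=1}^Nc(K_j)
\]
that serves every range $[p,q]$ for which at least $2\nu$ of the trees have their root left of $p$ and a leaf in $[p,q]$.
\end{lemma}
\begin{proof}
Sort the trees by their roots from left to right.
A \emph{cell} is a component of the closed half-plane minus the drawing of $G^\circ$.
Let $\varphi_a$ be the cell on the right-hand side of the arc $a$.

Let $l_1<\dots<l_s$ be the right leaves of $K_j$, and put $l_0=-\infty$ and $l_{s+1}=\infty$.
The path in $K_j$ from the root to a right leaf \emph{encloses} a bounded region of the half-plane, which lies on its right-hand side.
For a cell $\varphi$, let $\lambda_j(\varphi)$ be the number of these $s$ paths that do not enclose $\varphi$.
The \emph{window} of $K_j$ at $\varphi$ is the open real interval
\[
H_j(\varphi)=(l_\lambda,\,l_{\lambda+1}),\qquad\text{where }\lambda=\lambda_j(\varphi).
\]
It contains no right leaf of $K_j$.
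If $\varphi$ contains a point $\xi>\rt(K_j)$ of the axis, then $\lambda_j(\varphi)$ is the number of right leaves left of $\xi$, and so $\xi\in H_j(\varphi)$.

Let $\nu_i=\nu/2^i$, and let $L$ be the index with $\nu_L=16$.
We will choose \emph{samples} $S_0,\dots,S_L\subseteq\{1,\dots,N\}$, where $S_L$ contains all indices.
For each cell $\varphi$, let $A_0(\varphi)=\{1,\dots,N\}$, and for $i=0,\dots,L$ define
\begin{align*}
J_{i,j}(\varphi)&=\bigcap\,\{H_h(\varphi): h<j,\ h\in A_i(\varphi)\cap S_i\},\\
A_{i+1}(\varphi)&=\{j\in A_i(\varphi): \text{at least $\nu_i$ trees $K_h$ with $h<j$ and $h\in A_i(\varphi)$}\\
&\hspace{8em}\text{have a right leaf in }J_{i,j}(\varphi)\}.
\end{align*}
An intersection of no windows is $\mathbb R$.
Note that $A_{L+1}(\varphi)=\emptyset$, by the choice of $S_L$.
Say that $K_j$ is \emph{picked at} $\varphi$ if $j\in A_i(\varphi)\cap S_i$ for some $i$.
Let $B$ consist of the arcs $a$ that belong to a tree picked at $\varphi_a$.

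\begin{claim}\label{cl:cost}
The samples can be chosen in polynomial time so that $B$ satisfies the cost bound.
\end{claim}
\begin{proof}
Suppose that $S_0,\dots,S_{i-1}$ have been fixed, where $i<L$.
This fixes all sets $A_i(\varphi)$.
Let $S_i$ contain each index with probability $16/\nu_i$, pairwise independently.
Fix a cell $\varphi$ and $j\in A_i(\varphi)$.
For the indices $h<j$ in $A_i(\varphi)$, write $H_h(\varphi)=(\alpha_h,\beta_h)$.
Let $\alpha$ be the largest $\alpha_h$ and $\beta$ the smallest $\beta_h$ among those in $S_i$, with $\alpha=-\infty$ and $\beta=\infty$ if there are none.

If $K_h$ has a right leaf in $J_{i,j}(\varphi)=(\alpha,\beta)$, then $\alpha_h>\alpha$ or $\beta_h<\beta$.
So if $j\in A_{i+1}(\varphi)$, then $S_i$ misses the $\nu_i/2$ indices with largest $\alpha_h$, or the $\nu_i/2$ indices with smallest $\beta_h$.
With ties broken in a fixed way, these two sets do not depend on $S_i$.
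Each contains $8$ sampled indices in expectation, and so by Chebyshev's inequality is missed with probability at most $1/8$.
Thus $\Pr[j\in A_{i+1}(\varphi)]\le1/4$.

Let $P_i$ be the sum of $c_a$ over the pairs $(j,a)$ with $a\in K_j$ and $j\in A_i(\varphi_a)$, and let $C_i$ be the part of this sum with $j\in S_i$.
Then $\mathbb E[C_i]=16P_i/\nu_i$ and $\mathbb E[P_{i+1}]\le P_i/4$, so some outcome satisfies
\[
C_i+\frac{32P_{i+1}}{\nu_{i+1}}\le\frac{32P_i}{\nu_i}.
\]
We find such an $S_i$ by searching a pairwise independent sample space of polynomial size.
Finally, $C_L=P_L\le32P_L/\nu_L$.
Summing up gives $c(B)\le\sum_iC_i\le32P_0/\nu$, as required.
\end{proof}

\begin{claim}\label{cl:serve}
If $B$ does not serve $[p,q]$, then fewer than $2\nu$ of the trees have their root left of $p$ and a leaf in $[p,q]$.
\end{claim}
\begin{proof}
We may assume $p>1$.
Let $W$ be the set of nodes of $G^\circ$ that are reachable along $B$ from corners outside $[p,q]$.
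It contains no corner of $[p,q]$.
After adding the gaps to $G^\circ$ as edges, the graph is connected, and so are $W$ and $[p,q]$.
Applying (F2) to the component of $[p,q]$ outside $W$ gives a chord for $[p,q]$ such that every arc crossing it has its outer end in $W$ and its inner end outside $W$.
So no arc of $B$ crosses to the inner side.
We let the chord run from the point $p-\frac12$ to the point $q+\frac12$, so that its inner side is on its right.
Let $\varphi$ and $\psi$ be its first and last cell.

Let $K_1,\dots,K_e$ be the trees with root left of $p$.
The \emph{word} of a cell $\chi$ has length $e$; its $j$-th letter is $\lambda_j(\chi)$ if $K_j$ is picked at $\chi$, and $-1$ otherwise.
By induction on $j$, the first $j-1$ letters determine which sets $A_i(\chi)$ contain $j$, because the definition of these sets only uses windows of earlier picked trees.
Hence, if the words of two cells first differ in position $j$, then $K_j$ is picked at both cells.

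The words cannot increase lexicographically along the chord.
Indeed, suppose that they increase when the chord crosses an arc $a$, with the first difference in position $j$.
Then $\lambda_j$ increases, so the chord leaves a region enclosed by a path of $K_j$.
This means that $a\in K_j$ and that the chord crosses $a$ from right to left.
So the chord comes from $\varphi_a$, where $K_j$ is picked, and thus $a\in B$.
Also, $a$ crosses the chord from left to right, that is, to the inner side.
This is a contradiction.

On the other hand, $\lambda_j(\psi)-\lambda_j(\varphi)$ is the number of leaves of $K_j$ in $[p,q]$ for each $j\le e$, and in particular is nonnegative.
So the word of $\psi$ is not smaller than that of $\varphi$, and the two are equal.
It follows that each tree $K_j$ with $j\le e$ that is picked at $\varphi$ has no leaf in $[p,q]$, and hence $H_j(\varphi)\supseteq[p,q]$.
Therefore $J_{i,j}(\varphi)\supseteq[p,q]$ for all $i$ and all $j\le e$.

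Let $R$ be the set of indices $j\le e$ for which $K_j$ has a leaf in $[p,q]$.
By the last inclusion, all but the first $\nu_i$ members of $R\cap A_i(\varphi)$ belong to $A_{i+1}(\varphi)$.
Since $A_{L+1}(\varphi)$ is empty, $|R|\le\nu_0+\dots+\nu_L<2\nu$.
\end{proof}

Claims~\ref{cl:cost} and~\ref{cl:serve} prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heavy}]
Let $\sigma$ be the size of the support of $z$, and let $\nu$ be the least power of two with $\nu\ge\max\{16,12\sigma\}$.
List each full tree $K$ exactly $\lfloor50\nu\min\{z_K,1\}\rfloor$ times.
For a right-heavy range $[p,q]$, at least $50\nu/24-\sigma\ge2\nu$ listed trees have their root left of $p$ and a leaf in $[p,q]$.
So Lemma~\ref{lem:sampling} serves all right-heavy ranges at cost at most $32\cdot50\sum_Kz_Kc(K)\le1600\,c^Tx$.
Add the trees of Lemma~\ref{lem:complement}, and repeat both steps in the mirror image.
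The total cost is at most $2\,(1600+48)\,c^Tx$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:laminar}}\label{sec:laminar}
We first show that a deficient set cannot receive almost all of its flow through five bridges.
This is where the interval inequalities are used.

\begin{lemma}\label{lem:five}
Let $Q$ be a deficient set, and let $\calX$ be a set of at most five bridges with nonempty interiors.
Then $\sum_{X\notin\calX}g_X(Q)\ge1/6$.
\end{lemma}
\begin{proof}
For each bridge $X\notin\calX$, add to $Q$ a subset of the interior of $X$ that attains $g_X(Q)$.
Let $Y$ be a component of the resulting set that contains a terminal $t$.
Let $N_1,\dots,N_h$ be the interiors of the bridges in $\calX$; they are disjoint from $Y$.
No arc of $B$ enters $Y$.
The arcs that enter $Y$ from outside $N_1\cup\dots\cup N_h$ have $x$-value at most $g:=\sum_{X\notin\calX}g_X(Q)$.

Let $\hat G$ be the plane graph formed by $G$ and $M$.
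Let $N_0$ be the component of $r$ in $\hat G-(Y\cup N_1\cup\dots\cup N_h)$, and let $W$ be the union of $N_0$ and those $N_i$ that are adjacent to it.
Let $Y^*$ be the component of $\hat G-W$ that contains $Y$.
Every edge between $N_0$ and $Y^*$ has an end in $Y$.
Arcs of $B$ have no end in $N_1\cup\dots\cup N_h$, so none of them enters $Y^*$.

Let $\Gamma$ be the curve around $Y^*$ given by (F2).
It separates $t$ from $r$, so it crosses $M$, and it crosses each edge of $M$ at most once.
Cutting along $M$ therefore divides $\Gamma$ into chords.
For each of them, take as inner side the side on which it locally faces $Y^*$, and let $I$ be the interval on that side.
By flow conservation at non-terminals, the net flow of $f^t$ across this chord into $Y^*$ equals $\ex_{f^t}(I)$.
These net flows sum to $1$.
None of the intervals is heavy, since a path of $B$ serving it would contain an arc entering $Y^*$.
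So each chord carries net flow at most $1/12$.

Traverse $\Gamma$ once, starting at an edge of $M$, and label each crossed edge by the index $i$ for which it has an end in $N_i$.
The sets $N_i$ that occur are disjoint, connected, and on the same side of $\Gamma$.
Thus the sequence of labels has no subsequence $i,j,i,j$ with $i\ne j$.
Such a sequence on at most six symbols has at most $2\cdot6-1=11$ maximal runs of equal symbols~\cite{DS}.
Edges of $M$ have label $0$.
So at most ten runs have a nonzero label, and each of these lies within one chord.
All other chords only cross arcs between $N_0$ and $Y$, and together they carry net flow at most $g$ because $f^t\le x$.
Hence $1\le10/12+g$.
\end{proof}

Now let $\calL$ be as in Theorem~\ref{thm:laminar}.
We would like to contract its members and apply (F1), but they need not be connected, so we first pass to a related family.
Call a bridge \emph{pure} if the members of $\calL$ that it touches form a chain.
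For $U\in\calL$, let $\bar U$ be the union of $U$ and the interiors of the pure bridges that touch $U$.
The map $U\mapsto\bar U$ preserves both inclusion and disjointness.
Hence the components of the graphs $G[\bar U]$, for $U\in\calL$, form a laminar family $\calC$ of connected node sets.

Call a bridge \emph{special} if it touches three pairwise disjoint members of $\calC$.
Every branching bridge is special.
A special bridge has at least three attachments, and therefore a nonempty interior.
It is not pure, because the interior of a pure bridge lies in every member of $\calC$ that the bridge touches.
So the interiors of special bridges are disjoint from all members of $\calC$.

\begin{lemma}\label{lem:count}
Some minimal member of $\calC$ is touched by at most five special bridges.
\end{lemma}
\begin{proof}
Let $C_1,\dots,C_\ell$ be the minimal members.
We grow them into disjoint connected \emph{parts} by going through the other members $C$ of $\calC$ in order of increasing size.
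When we reach $C$, it contains at least one part, and it contains every part that it meets.
As $C$ is connected, we can add its unassigned nodes one by one to adjacent parts inside $C$.
In the end, if a node of a member $C$ lies in the part grown from $C_i$, then $C_i\subseteq C$.
So no part meets two disjoint members of $\calC$, and each special bridge touches at least three parts.

Suppose that there are $s\ge1$ special bridges, as otherwise we are done.
Contract their interiors and the parts.
By (F1), the number $e$ of touching pairs of a special bridge and a part satisfies $3s\le e\le2(\ell+s)-4$.
Thus $s<2\ell$ and $e<6\ell$.
So some part, and with it some $C_i$, is touched by at most five special bridges.
\end{proof}

Let $C$ be the member given by Lemma~\ref{lem:count}, and let $\calX$ be the set of special bridges touching it.
Choose $U\in\calL$ minimal such that $C$ is a component of $G[\bar U]$, and put $Q=C\cap Z^+\subseteq U$.
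The set $Q$ is nonempty.
It is deficient, since an arc of $B$ with head in $Q$ has its tail in $U$, and hence in $C$.
Moreover,
\begin{equation}\label{eq:disjoint}
C\cap\bar U'=\emptyset\qquad\text{for all }U'\in\calL\text{ with }U'\subsetneq U.
\end{equation}
Otherwise a component of $G[\bar U']$ would lie in $C$.
It would equal $C$ by the minimality of $C$, contrary to the choice of $U$.

\begin{lemma}\label{lem:attach}
If a bridge $X$ touches $Q$ and is not special, then all attachments of $X$ in $U$ lie in $Q$.
\end{lemma}
\begin{proof}
Suppose that $X$ touches a second component $C'$ of $G[\bar U]$.
Then $X$ is not pure, since a pure bridge connects all of its attachments in $U$ within $G[\bar U]$.
So $X$ touches two disjoint sets $U_1,U_2\in\calL$.
If one of them, say $U_1$, is disjoint from $U$, then $C$, $C'$ and a component of $G[\bar U_1]$ show that $X$ is special.
Otherwise both are proper subsets of $U$, by laminarity.
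Then, by \eqref{eq:disjoint}, $C$ and one component each of $G[\bar U_1]$ and $G[\bar U_2]$ show that $X$ is special.
Both cases contradict our assumption.
\end{proof}

Consider a bridge $X\notin\calX$ with $g_X(Q)>0$.
It touches $Q$, so it is not special, and hence not branching.
By Lemma~\ref{lem:attach}, it satisfies $g_X(U)=g_X(Q)$.
Lemma~\ref{lem:five} now gives
\[
\sum_{X\text{ not branching}}g_X(U)\ \ge\ \sum_{X\notin\calX}g_X(Q)\ \ge\ \frac16,
\]
which proves Theorem~\ref{thm:laminar}. \qed

\end{document}
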